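\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\cL}{\mathcal L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\disc}{\operatorname{disc}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Quillen's conjecture on the Chern subring]{Failure of Quillen's conjecture on the Chern subring at every prime and over every ring of $S$-integers}
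\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If $A$ is a ring of $S$-integers containing $1/p$ and a primitive $p$th root of unity, a conjecture of Quillen asserts that $H^*(\GL_n(A);\FF_p)$ is free over the subring generated by Chern classes. We show that for every $p$ and every such $A$ this is false once $n\geq\max\{32,4p+2\}$, and that the projective dimension grows linearly with $n$. For $A=\ZZ[\zeta_p,1/p]$ with $p=11$ or $p\geq17$, we show that it is false for all $n\geq2$.
\end{abstract}

\keywords{Chern classes, arithmetic groups, Quillen's conjecture}
\subjclass[2020]{11F75, 20J06, 55R40}

\maketitle

\section{Introduction}\label{s:intro}

Let $p$ be a prime and let $K\subset\CC$ be a number field containing a primitive $p$th root of unity $\zeta_p$. Let $A$ be the ring of $S$-integers of $K$, where $S$ is a finite set of places including the infinite places and those above $p$. The Chern classes of the inclusion $\GL_n(A)\to\GL_n(\CC)$ generate a polynomial subring $\FF_p[c_1,\ldots,c_n]$ of the mod-$p$ cohomology of $\GL_n(A)$, which we call the \textit{Chern subring}. In his work on the spectra of cohomology rings, Quillen proposed the following \cite[Conjecture 14.7]{Q71}:

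\begin{conj}\label{c:quillen}
$H^*(\GL_n(A);\FF_p)$ is a free module over the Chern subring.
\end{conj}

For $A=\ZZ[1/2]$ this was proved by Mitchell \cite{M92} when $n=2$ and by Henn \cite{H99} when $n=3$. Anton \cite{A99} proved it for $\ZZ[\zeta_3,1/3]$ when $n=2$. Henn, Lannes and Schwartz \cite{HLS95} observed that for $\ZZ[1/2]$ the conjecture forces cohomology to be detected on the diagonal matrices, and Dwyer \cite{D98} showed that such detection fails for $n\geq32$. Henn and Lannes lowered this bound to $14$ (see \cite{RW15}), and Anton \cite{A99} obtained counterexamples for $\ZZ[\zeta_3,1/3]$ and $n\geq27$. The problem of finding the range of validity of the conjecture is discussed by Rahm and Wendt \cite{RW15}. We know of no earlier counterexample with $p\geq5$.

Our aim is to show that there is no pair $(p,A)$ for which the conjecture holds in all ranks. Our argument has a parallel in a principle established by Green and Leary \cite{GL98} for finite groups and by Leary and Semeraro \cite{LS24} for fusion systems: the spectrum of the whole cohomology ring distinguishes embeddings of an elementary abelian group up to conjugacy, whereas Chern classes distinguish them only by their characters. We use a similar geometric statement which applies to all finite $p$-groups. The homotopy fibre $M$ of $B\GL_n(A)\to B\GL_n(\CC)$ carries an action of $\GL_n(\CC)$, and for a finite subgroup $P$ the components of $M^P$ are the conjugacy classes of embeddings $P\to\GL_n(A)$ with one prescribed character (see Proposition \ref{p:fixed}).

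Write $\delta_n(A)$ for the projective dimension of $H^*(\GL_n(A);\FF_p)$ over the Chern subring, so that Conjecture \ref{c:quillen} says $\delta_n(A)=0$. Our first main result is:

\begin{thm}\label{t:main1}
For all $n$ we have $\delta_n(A)\geq\lfloor n/d\rfloor$, where:
\begin{itemize}
\item[(1)] $d=8$ if $p$ is odd and divides $|\Pic(A)|$;
\item[(2)] $d=4p+2$ if $S$ contains at least two finite places;
\item[(3)] in all remaining cases, $d=32$, $27$, $25$ or $p$, according as $p=2$, $p=3$, $p=5$ or $p\geq7$.
\end{itemize}
In particular, Conjecture \ref{c:quillen} is false for every $p$, every $A$ and every $n\geq\max\{32,4p+2\}$.
\end{thm}

For the proof we first show that $\delta_n(A)$ is superadditive in $n$ (Proposition \ref{p:superadd}). If $\delta_n(A)=0$, the cohomology of $M$ is governed by the fixed points of an elementary abelian subgroup of rank $n$. This has two consequences: cohomology is detected on split tori (Proposition \ref{p:detect}), and the Hecke operators at principal primes act by binomial coefficients (Proposition \ref{p:scalar}). In cases (1) and (2) we use algebraic $K$-theory to construct classes that are not detected. In case (3) we pass to the fixed points of a cyclic group, where other Hecke eigenvalues appear.

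The use of cyclotomic class groups in case (3) is Dwyer's idea \cite{D98}. His method, which Anton pursued at odd regular primes \cite{A99,A03}, compares $B\GL_n(A)$ with an \'etale model and requires knowledge of the image of restriction to the diagonal matrices. Hecke operators allow us to do without this. Their compatibility with Smith theory is due to Ash \cite{As03} and to Treumann and Venkatesh \cite{TV16}, and eigenclasses arising from cyclotomic class groups already occur in \cite{As92}.

The examples in \cite{M92,H99,D98,A99} all belong to the family $\ZZ[\zeta_p,1/p]$. For this family our second main result reaches the smallest possible rank:

\begin{thm}\label{t:main2}
Let $A=\ZZ[\zeta_p,1/p]$, where $p=11$ or $p\geq17$. Then $\delta_n(A)\geq\lfloor n/2\rfloor$ for all $n$. In particular, Conjecture \ref{c:quillen} is false for every $n\geq2$.
\end{thm}

Here the eigenvalues that contradict Proposition \ref{p:scalar} come from modular forms of level $p$, by base change.

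Together the two theorems leave only finitely many cases with $n\geq2$ in this family: one must have $p=2,3,5,7$ or $13$, and $n<32,27,25,7$ or $13$ respectively. We do not decide these, and in particular we do not improve the known bounds for $\ZZ[1/2]$ and $\ZZ[\zeta_3,1/3]$. Nor do we know whether $d$ in Theorem \ref{t:main1} can be chosen independently of $p$.

\section{Class groups and $K$-groups}\label{s:arith}

We keep the notation $p$, $K$, $S$, $A$ of Section \ref{s:intro}. Cohomology has coefficients in $\FF_p$ unless others are shown.

\subsection{Class groups of cyclotomic fields}
Let $F_m=\QQ(\zeta_{p^m})$, let $C_m$ be its class group and write $|C_m|=h_m=h_m^+h_m^-$ as usual. There is a unique prime of $F_m$ above $p$, and it is principal.

\begin{thm}\label{t:wash}
The following hold.
\begin{itemize}
\item[(1)] If $p\nmid h_1$, then $p\nmid h_m$ for all $m$.
\item[(2)] $h_{m-1}^+$ divides $h_m^+$.
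\item[(3)] If $\varphi(p^m)\geq220$, then $\log h_m^-\geq\frac14\log|\disc F_m|-1.08\,\varphi(p^m)$.
\end{itemize}
\end{thm}

\begin{proof}
See \cite[Sections 10.1 and 11.3]{W97}.
\end{proof}

\begin{lem}\label{l:growth}
Suppose that $p\nmid h_1$, $m\geq2$ and $p^m\geq49$. Then $\Gal(F_m/F_{m-1})$ acts non-trivially on $C_m$.
\end{lem}

\begin{proof}
If the action is trivial, then the norm followed by extension of ideals is the $p$th power map on $C_m$. This map is onto by Theorem \ref{t:wash}(1), so $h_m\leq h_{m-1}$. By Theorem \ref{t:wash}(2) it therefore suffices to prove that $h_m^->h_{m-1}^-$.

Put $\varphi=\varphi(p^m)$ and $\lambda=\log p^m$. If $\varphi\leq256$, then $p^m$ is one of $49$, $64$, $81$, $121$, $125$, $128$, $169$, $243$, $256$, $512$, and the inequality can be read from the table of relative class numbers in \cite{W97}. So assume that $\varphi>256$. Theorem \ref{t:wash}(3) gives
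$$\log h_m^-\geq\frac{\varphi}{4}\Bigl(\lambda-\frac{\log p}{p-1}-4.32\Bigr).$$
Let $e=p^{m-1}$. By the class number formula, $h_{m-1}^-\leq2e\prod_\chi|B_{1,\chi}/2|$, where $\chi$ runs over the odd characters modulo $e$ and $B_{1,\chi}=\sum_{a=1}^{e-1}(a/e-1/2)\chi(a)$. Since $\sum_{a=1}^{e-1}(a/e-1/2)^2\leq e/12$, orthogonality shows that the mean of $|B_{1,\chi}/2|^2$ is at most $e/24$. Comparing arithmetic and geometric means gives
$$\log h_{m-1}^-\leq\lambda+\frac{\varphi}{4p}\bigl(\lambda-\log(24p)\bigr).$$
If $p$ is odd, then $p^m\geq289$, and the first bound exceeds the second by at least $\frac{\varphi}{6}(\lambda-5.17)-\lambda>0$. If $p=2$, then $p^m\geq1024$, and it exceeds it by at least $\frac{\varphi}{8}(\lambda-6.17)-\lambda>0$.
\end{proof}

\subsection{Algebraic $K$-theory}
We write $\mu(F)$ for the group of roots of unity of a field $F$. Recall that $B\GL(F)^+\simeq B\SL(F)^+\times BF^\times$, with the first factor simply connected. For $p$ odd, $\zeta_p$ determines a Bott element $b\in K_2(A;\ZZ/p)$.

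\begin{thm}\label{t:ktheory}
The following hold.
\begin{itemize}
\item[(1)] Restriction $H^i(\GL(A))\to H^i(\GL_n(A))$ is injective for $n\geq2i+2$.
\item[(2)] If $p$ is odd and $k$ is a finite residue field of $A$, then $K_2(k)=0$ and multiplication by $b$ is an isomorphism $K_1(k;\ZZ/p)\to K_3(k;\ZZ/p)$.
\item[(3)] The norm residue symbols at the non-complex places $v$ of $K$ give an exact sequence
$$K_2(K)\to\bigoplus_v\mu(K_v)\to\mu(K),$$
in which each summand maps onto $\mu(K)$.
\item[(4)] $K_2(\overline\QQ)=0$. If $p$ is odd and $i\geq2$, then the $p$-primary torsion of $K_{2i-1}(A)$ injects into $K_{2i-1}(\overline\QQ)$.
\item[(5)] $K_3(A)\to K_3(K)$ is injective, and the Milnor group $K_3^M(K)$ is detected by the sign symbols at the real places.
\end{itemize}
\end{thm}

\begin{proof}
Part (1) follows from van der Kallen's stability theorem \cite{K80}. For (2) see \cite{B78}. Part (3) is Moore's theorem \cite[Theorem 16.1]{Mi71}. For (4) see \cite[III.6.4, VI.2.5 and VI.8.2]{We13}, and for (5) see \cite[V.6.8 and III.7.2]{We13}.
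\end{proof}

\begin{lem}\label{l:projective}
Suppose that $S$ contains at least two finite places. Then there are a class $x\in H^2(\GL(K))$ and a map $f:\CC P^p\to B\GL(A)^+$ such that the pullback of $x$ to $\CC P^p$ is non-zero.
\end{lem}

\begin{proof}
Let $v,w\in S$ be distinct finite places. By Theorem \ref{t:ktheory}(3) there is an element of $K_2(K)$ whose symbol at $v$ generates $\mu(K_v)$ and whose symbols away from $v$ and $w$ are trivial. Its tame symbols outside $S$ vanish, so it is the image of some $z\in K_2(A)$. As $p$ divides $|\mu(K_v)|$, some homomorphism $K_2(K)\to\FF_p$ is non-zero on the image of $z$. Let $x\in H^2(B\GL(K)^+)$ induce this homomorphism on $\pi_2$.

We claim that $z\theta=0$ in $K_{2p-1}(A)$ for every $p$-primary element $\theta$ of the stable stem $\pi^s_{2p-3}$. For $p$ odd, $z\theta$ is $p$-primary torsion and dies in $K_{2p-1}(\overline\QQ)$ because $z$ dies in $K_2(\overline\QQ)$, so Theorem \ref{t:ktheory}(4) applies. For $p=2$, the non-zero element of $\pi_1^s$ acts as $\{-1\}\in K_1(A)$. The image of $z\cdot\{-1\}$ in $K_3(K)$ comes from an element of $K_3^M(K)$ with trivial sign symbols, so Theorem \ref{t:ktheory}(5) applies.

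Now work with $p$-local spectra. Since $\pi_i^s$ has no $p$-torsion for $0<i<2p-3$, there is a retraction $r:\Sigma^\infty\CC P^{p-1}\to S^2$. The composite of $r$ with the attaching map of the top cell of $\CC P^p$ lies in $\pi^s_{2p-3}$. By the claim, $z\circ r$ extends to a map from $\Sigma^\infty\CC P^p$ to the $p$-localized $K$-theory spectrum of $A$. Clearing denominators and taking the adjoint gives a map $f:\CC P^p\to B\GL(A)^+$ whose restriction to $S^2$ is a multiple of $z$ by an integer prime to $p$.
\end{proof}

\section{Cohomology of $\GL_n(A)$ and the Chern subring}\label{s:chern}

Put $\Gamma=\GL_n(A)$ and $G=\GL_n(\CC)$, the latter with its usual topology. Let $R=H^*(BG)=\FF_p[c_1,\ldots,c_n]$. By \cite{BS76}, each group $H^i(\Gamma;\ZZ)$ is finitely generated.

\subsection{The fibre of the classifying map}
For $v\in S$, let $X_v$ be the symmetric space of $\GL_n(K_v)$ if $v$ is infinite and its extended Bruhat--Tits building if $v$ is finite. Then $X=\prod_{v\in S}X_v$ is a finite-dimensional, locally compact, complete CAT(0) space. The group $\GL_n(K)$ acts on it by isometries, and $\Gamma$ acts properly. The fixed set of a finite subgroup is non-empty and convex, and hence contractible.

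\begin{defn}
Let $M=M_n=\Gamma\backslash(G\times X)$, where $\Gamma$ acts diagonally on the left. We let $G$ act on $M$ by $[g,x]u=[gu,x]$.
\end{defn}

The action of $\Gamma$ on $G\times X$ is free and proper. So for a closed subgroup $P\leq G$, the Borel construction $M_{hP}$ is the homotopy pullback of
$$B\Gamma\longrightarrow BG\longleftarrow BP.$$
In particular $H_G^*(M)=H^*(\Gamma)$, and $M$ is the homotopy fibre of $B\Gamma\to BG$.

Let $E=E_n\leq G$ be the group of diagonal matrices of order dividing $p$. Let $Q=\FF_p[t_1,\ldots,t_n]\subseteq H^*(E)$ be generated by the first Chern classes of the coordinate characters. Then $R=Q^{\Sigma_n}$, the ring $Q$ is free over $R$, and $H^*(E)$ is free over $Q$.

\begin{prop}\label{p:basechange}
The following hold.
\begin{itemize}
\item[(1)] The map $H^*(\Gamma)\to H_E^*(M)$ is injective, and $H_E^*(M)$ has projective dimension $\delta_n(A)$ over $Q$.
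\item[(2)] If $\delta_n(A)=0$, then $H^*(\Gamma)\to H^*(M)$ is surjective.
\end{itemize}
\end{prop}

\begin{proof}
As $H^*(E)$ is free over $R$, the Eilenberg--Moore spectral sequence gives $H_E^*(M)\cong H^*(E)\otimes_RH^*(\Gamma)$. This contains $H^*(\Gamma)$, and as a $Q$-module it is a direct sum of shifted copies of $Q\otimes_RH^*(\Gamma)$. Tensoring with $Q$ takes a minimal graded free resolution over $R$ to one over $Q$, which proves (1). If $H^*(\Gamma)$ is free over $R$, the spectral sequence for $P=1$ gives $H^*(M)\cong\FF_p\otimes_RH^*(\Gamma)$.
\end{proof}

\subsection{Characters and fixed points}
Let $P\leq G$ be finite. For a homomorphism $\rho:P\to\Gamma$, write $\Gamma_\rho$ for the centralizer of $\rho(P)$ in $\Gamma$, and put
$$G_\rho=\{g\in G\mid gug^{-1}=\rho(u)\mbox{ for all }u\in P\}.$$
This set is non-empty precisely when $\rho$ has the same character as the inclusion $P\to G$. It is then a coset of the connected group $C_G(P)$.

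\begin{prop}\label{p:fixed}
The components of $M^P$ are the spaces
$$M_\rho=\Gamma_\rho\backslash(G_\rho\times X^{\rho(P)}),$$
where $\rho$ runs over the $\Gamma$-conjugacy classes of homomorphisms $P\to\Gamma$ with the same character as $P\to G$. Equivalently, they are indexed by the isomorphism classes of $A$-free $A[P]$-modules with this character.
\end{prop}

\begin{proof}
The point $[g,x]$ is fixed by $u$ if and only if $gug^{-1}$ lies in $\Gamma$ and fixes $x$. So the preimage of $M^P$ in $G\times X$ is the disjoint union, over all $\rho$ with the given character, of the connected sets $G_\rho\times X^{\rho(P)}$. The stabilizers in $\Gamma$ of points near $x$ lie in the finite stabilizer of $x$, so $\rho$ is locally constant on this union. Now divide by $\Gamma$.
\end{proof}

\begin{defn}
A \textit{split torus} of $\Gamma$ is a subgroup $\prod_i\Aut_A(L_i)$, where $A^n=L_1\oplus\cdots\oplus L_n$ is a decomposition into modules of rank one.
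\end{defn}

Every split torus is conjugate in $\GL_n(K)$ to the diagonal group $(A^\times)^n$. Since $A$ contains $1/p$ and $\zeta_p$, an $A[E]$-module is the direct sum of its eigenspaces. Thus for $P=E$ the groups $\Gamma_\rho$ in Proposition \ref{p:fixed} are split tori.

\section{Localization and Hecke operators}\label{s:local}

\subsection{Restriction to elementary abelian subgroups}
We use the localization theorem in the following form. It is a statement about sheaf cohomology, but we apply it only to locally contractible spaces, for which singular cohomology is the same.

\begin{thm}\label{t:local}
Let an elementary abelian $p$-group $V$ act on a finite-dimensional locally compact metrizable space $Y$, and let $D\leq V$. Then restriction $H_V^*(Y)\to H_V^*(Y^D)$ becomes an isomorphism on inverting the first Chern classes of those characters of $V$ that are non-trivial on $D$. If $D=V$ has order $p$, it is an isomorphism in all large degrees.
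\end{thm}

\begin{proof}
See \cite[Section 4]{Q71}.
\end{proof}

The next result is the observation of \cite{HLS95}, in a form that allows for the class group.

\begin{prop}\label{p:detect}
Suppose that $\delta_n(A)=0$. Then $H_E^*(M)\to H_E^*(M^E)$ is injective, and a class in $H^*(\Gamma)$ that vanishes on every split torus is zero.
\end{prop}

\begin{proof}
The kernel of the restriction map is $Q$-torsion by Theorem \ref{t:local}, while $H_E^*(M)$ is $Q$-free by Proposition \ref{p:basechange}(1). So the kernel is zero, and $H^*(\Gamma)$ injects into $\prod_\rho H_E^*(M_\rho)$. The map $(M_\rho)_{hE}\to B\Gamma$ factors through $B\Gamma_\rho$, and $\Gamma_\rho$ is a split torus.
\end{proof}

\begin{prop}\label{p:superadd}
For $r,s\geq1$ we have $\delta_{r+s}(A)\geq\delta_r(A)+\delta_s(A)$.
\end{prop}

\begin{proof}
Let $n=r+s$, and let $D\leq E$ be the subgroup of order $p^2$ whose elements are scalar on the first $r$ coordinates and on the last $s$. Let $Y$ be the component of $M^D$ indexed by the inclusion $D\to\Gamma$. It is $E$-invariant. By Proposition \ref{p:fixed} and the contractibility of $X^D$,
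$$H_E^*(Y)\cong H_{E_r}^*(M_r)\otimes H_{E_s}^*(M_s).$$
So $H_E^*(Y)$ has projective dimension $\delta_r(A)+\delta_s(A)$ over $Q$.

Let $Q'\subseteq Q$ be the subring, and $\fp\subset Q$ the prime ideal, generated by the linear forms vanishing on $D$. Write $E=D\times D'$. As $D$ acts trivially on $Y$, we have $H_E^*(Y)\cong H^*(D)\otimes H_{D'}^*(Y)$, a direct sum of shifted copies of $Q\otimes_{Q'}H_{D'}^*(Y)$. Hence it has a minimal free resolution whose differentials have entries in $\fp$, and its projective dimension is unchanged by localizing at $\fp$. By Theorem \ref{t:local}, $H_E^*(Y)_\fp$ is a direct summand of $H_E^*(M)_\fp$. The latter has projective dimension at most $\delta_n(A)$.
\end{proof}

\subsection{Hecke operators}
Let $\fq=\pi A$ be a non-zero principal prime ideal and let $0\leq j\leq n$. Let $\cL_j$ be the finite set of submodules $\Lambda\subseteq A^n$ with $A^n/\Lambda\cong(A/\fq)^j$. Because $\fq$ is principal, each such $\Lambda$ is free, and so equals $\gamma A^n$ for some $\gamma\in\GL_n(K)$. Put $M'=\Gamma\backslash(G\times X\times\cL_j)$ and define $G$-maps $\alpha,\beta:M'\to M$ by
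$$\alpha[g,x,\Lambda]=[g,x],\qquad\beta[g,x,\gamma A^n]=[\gamma^{-1}g,\gamma^{-1}x].$$
The map $\alpha$ is a finite covering, so it has a transfer $\alpha_!$.

\begin{defn}
The \textit{Hecke operator} $T_j=T_{\fq,j}$ is $\alpha_!\beta^*$.
\end{defn}

It acts compatibly on $H_G^*(M)$, $H_E^*(M)$ and $H^*(M)$. On $H_G^*(M)=H^*(\Gamma)$ it is the usual double coset operator, and is defined for any constant coefficients.

For $P\leq G$ finite, $P$ acts on $\alpha^{-1}(M^P)$ by deck transformations. So $M'^P$ is open and closed in $\alpha^{-1}(M^P)$, and the maps $\alpha,\beta:M'^P\to M^P$ define an operator $T_j^P$ on the cohomology of $M^P$. Explicitly, if $(g,x)\in G_\rho\times X^{\rho(P)}$, then $[g,x,\Lambda]$ is fixed by $P$ if and only if $\Lambda$ is $\rho(P)$-invariant. In that case $\beta$ sends it to the component indexed by the $A[P]$-module $\Lambda$.

The following lemma and Corollary \ref{c:smith} are versions of results in \cite{As03,TV16}.

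\begin{lem}\label{l:commute}
Let $P_0\trianglelefteq P_1$ be finite subgroups of $G$ such that $V=P_1/P_0$ is an elementary abelian $p$-group. Then restriction
$$H_V^*(M^{P_0})\to H_V^*(M^{P_1})=H^*(V)\otimes H^*(M^{P_1})$$
intertwines $T_j^{P_0}$ with $1\otimes T_j^{P_1}$.
\end{lem}

\begin{proof}
The part of $M'^{P_0}$ lying over $M^{P_1}$ is a topological disjoint union $M'^{P_1}\sqcup Z$, where $Z^V$ is empty. Transfer commutes with pullback, so the two composites differ by a map that factors through the transfer $H_V^*(Z)\to H_V^*(M^{P_1})$. By Theorem \ref{t:local}, each element of $H_V^*(Z)$ is killed by a product of Chern classes of non-trivial characters. Such products act injectively on $H^*(V)\otimes H^*(M^{P_1})$, so this transfer is zero.
\end{proof}

\begin{prop}\label{p:scalar}
If $\delta_n(A)=0$, then $T_j$ acts as multiplication by $\binom nj$ on $H^*(\Gamma)$ and on $H^*(M)$.
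\end{prop}

\begin{proof}
Consider a component $M_\rho$ of $M^E$, with eigenspace decomposition $A^n=\bigoplus L_i$. The invariant members of $\cL_j$ are the modules $\gamma_IA^n$, where $I\subseteq\{1,\ldots,n\}$ has $j$ elements and $\gamma_I$ acts on $L_i$ as $\pi$ for $i\in I$ and as $1$ otherwise. So on $H^*(M_\rho)$ the operator $T_j^E$ is the sum of the maps induced by
$$[g,x]\mapsto[\gamma_I^{-1}g,\gamma_I^{-1}x].$$
Each of these is homotopic to the identity. Indeed, on $G_\rho$ we may use a path from $\gamma_I$ to $1$ in the connected abelian group $C_G(\rho(E))$, and on $X^{\rho(E)}$ we may move along geodesics. Both homotopies commute with $\Gamma_\rho$.

Thus $T_j^E=\binom nj$. By Lemma \ref{l:commute} and Proposition \ref{p:detect}, $T_j=\binom nj$ on $H_E^*(M)$. Now apply both parts of Proposition \ref{p:basechange}.
\end{proof}

\begin{cor}\label{c:smith}
If $\delta_n(A)=0$ and $P\leq G$ is a finite $p$-group, then $T_j^P-\binom nj$ is nilpotent on $H^*(M^P)$.
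\end{cor}

\begin{proof}
We use induction on $|P|$, the trivial group being covered by Proposition \ref{p:scalar}. Let $P_0\trianglelefteq P$ have quotient $V$ of order $p$. The operator $T_j^{P_0}-\binom nj$ is induced by a $V$-equivariant map of singular cochains, so it acts on the spectral sequence
$$H^*(V;H^*(M^{P_0}))\Rightarrow H_V^*(M^{P_0}).$$
By induction it is nilpotent on the $E_2$ page, and hence on each $H_V^i(M^{P_0})$. For large $i$, Theorem \ref{t:local} identifies this group with $\bigoplus_lH^l(M^P)$, and Lemma \ref{l:commute} identifies the operator with $T_j^P-\binom nj$.
\end{proof}

\section{Non-freeness in large rank}\label{s:large}

We treat the three cases of Theorem \ref{t:main1} in turn.

\subsection{Class number divisible by $p$}

\begin{prop}\label{p:case1}
If $p$ is odd and divides $|\Pic(A)|$, then $\delta_8(A)>0$.
\end{prop}

\begin{proof}
Choose a non-principal ideal $I$ with $I^p=aA$. Then $a\notin A^\times(K^\times)^p$, so by Kummer theory $\sqrt[p]{a}$ does not lie in the finite extension $K(\sqrt[p]{A^\times})$. By Chebotarev's theorem there is a prime $\fq$ of $A$, not containing $a$, such that every unit of $A$ is a $p$th power in $k=A/\fq$ but $a$ is not.

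All valuations of $a$ outside $S$ are divisible by $p$. The localization sequence therefore lifts the class of $a$ in $K_1(K;\ZZ/p)=K^\times/p$ to some $\tilde a\in K_1(A;\ZZ/p)$. Since $K_1(A_\fq;\ZZ/p)=A_\fq^\times/p$ injects into $K^\times/p$, the image of $\tilde a$ in $k^\times/p$ is the class of $a$, which is non-zero. By Theorem \ref{t:ktheory}(2), the element $b\tilde a\in\pi_3(B\GL(A)^+;\ZZ/p)$ has non-zero image in $K_3(k;\ZZ/p)$. As $B\SL(k)^+$ is $2$-connected, some $y\in H^3(\GL(k))$ is non-zero on this image. The pullback of $y$ to $\GL(A)$ is then non-zero, and by Theorem \ref{t:ktheory}(1) so is its pullback to $\GL_8(A)$.

The reduction of a split torus is conjugate in $\GL_8(k)$ to the coordinatewise map $(A^\times)^8\to(k^\times)^8$. By the choice of $\fq$ this map is zero on $H^1$. It is then zero on $H^3$, because every odd-degree class of $(k^\times)^8$ lies in the ideal generated by $H^1$. So $y$ vanishes on all split tori, and Proposition \ref{p:detect} gives the result.
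\end{proof}

\subsection{At least two finite places}

\begin{prop}\label{p:case2}
If $S$ contains at least two finite places, then $\delta_{4p+2}(A)>0$.
\end{prop}

\begin{proof}
Let $n=4p+2$ and take $x$ and $f$ from Lemma \ref{l:projective}. Let $\tau_1,\ldots,\tau_n$ be the first Chern classes of the coordinate characters of $(A^\times)^n$. The group $A^\times$ is the product of $\mu(K)$ and a free abelian group. So $H^*((A^\times)^n)$ is the tensor product of an exterior algebra with a polynomial ring, whose generators are the $\tau_i$, or their square roots if $p=2$ and $\sqrt{-1}\notin K$. In either case the $p$th power of a class of degree two lies in $\FF_p[\tau_1,\ldots,\tau_n]$.

The restriction of $x^p$ to $(A^\times)^n$ is invariant under permutation matrices. It is therefore a symmetric polynomial in the $\tau_i$, and there is a polynomial $\Phi$ without constant term such that
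$$y=x^p-\Phi(c_1,\ldots,c_p)\in H^{2p}(\GL(K))$$
vanishes on $(A^\times)^n$. As $y$ is defined on $\GL(K)$, it vanishes on every split torus of $\Gamma$.

The Chern classes of a flat bundle are rationally trivial, and $H^*(\CC P^p;\ZZ)$ is torsion-free. Hence $f^*c_i=0$ for $i>0$, and $f^*y=(f^*x)^p\neq0$. So $y$ is non-zero on $\GL(A)$, and by Theorem \ref{t:ktheory}(1) it is non-zero on $\Gamma$. Proposition \ref{p:detect} now applies.
\end{proof}

\subsection{One finite place}
Put $L_m=KF_m$ and $B_m=A[\zeta_{p^m}]$. The group $\Gal(L_m/K)$ is a $p$-group. Since $p$ is invertible in $A$, the ring $B_m$ is the integral closure of $A$ in $L_m$, and it is unramified and free over $A$. Let $J_m$ be the kernel of the norm $\Pic(B_m)\to\Pic(A)$. The following lemma needs no assumption on $S$.

\begin{lem}\label{l:kernel}
If $n=[L_m:K]$ and $\delta_n(A)=0$, then $J_m$ is a $p$-group.
\end{lem}

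\begin{proof}
Embed $P=\langle\zeta_{p^m}\rangle$ in $G$ through its action on $B_m\cong A^n$. An $A$-free $A[P]$-module with the same character becomes isomorphic to $L_m$ over $K$, and so is isomorphic to a fractional ideal of $B_m$. The Steinitz class over $A$ of such an ideal is its norm. Proposition \ref{p:fixed} thus identifies $\pi_0(M^P)$ with $J_m$.

Let $\kappa\in J_m$, and choose a prime $\fQ$ of $B_m$ in the class $\kappa$ that has degree one over $A$. Then $\fq=\fQ\cap A$ is the norm of $\fQ$, so it is principal. It splits into the $n$ distinct primes $\fQ^\sigma$, where $\sigma\in\Gal(L_m/K)$. The $P$-invariant submodules of an ideal $I$ with quotient $(A/\fq)^j$ are the products of $I$ with $j$ distinct primes $\fQ^\sigma$. So any character $\psi:J_m\to\overline\FF_p^\times$, regarded as an element of $H^0(M^P;\overline\FF_p)$, is an eigenvector of $T_{\fq,j}^P$. Its eigenvalue is the $j$th elementary symmetric function of the numbers $\psi(\kappa^\sigma)$. By Corollary \ref{c:smith},
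$$\prod_\sigma\bigl(t+\psi(\kappa^\sigma)\bigr)=(t+1)^n\quad\mbox{in }\overline\FF_p[t].$$
Hence $\psi(\kappa)=1$ for all $\psi$ and $\kappa$, and $J_m$ is a $p$-group.
\end{proof}

\begin{lem}\label{l:norm}
If $S$ contains only one finite place, then the order of the cokernel of the norm $\Pic(B_m)\to C_m$ divides $[L_m:K]$.
\end{lem}

\begin{proof}
The norm is well defined because the prime of $F_m$ above $p$ is principal. By class field theory its cokernel has order $e=[H:F_m]$, where $H$ is the intersection of $L_m$ with the Hilbert class field of $F_m$. The prime above $p$ splits completely in $H/F_m$. So $H$ has $e$ places above $p$, all of the same degree over $\QQ_p$.

The group $\Gal(L_m/K)$ is transitive on the places of $L_m$ above $p$. Their number therefore divides $[L_m:K]$, and they too have a common degree over $\QQ_p$. It follows that equally many lie over each of the $e$ places of $H$, so $e$ divides their number.
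\end{proof}

\begin{prop}\label{p:case3}
Suppose that $S$ contains only one finite place, and that $p=2$ or $p\nmid|\Pic(A)|$. Then $\delta_n(A)>0$ for some $n\leq d$, where $d$ is as in Theorem \ref{t:main1}(3).
\end{prop}

\begin{proof}
We have $p\nmid h_1$. This is clear for $p=2$, and for $p$ odd it follows from Lemma \ref{l:norm} with $m=1$. By Theorem \ref{t:wash}(1) and Lemma \ref{l:norm}, each $C_m$ has order prime to $p$, and the norm $\Pic(B_m)\to C_m$ is onto. This norm commutes with $\Gal(L_m/K)$.

Let $m_0\geq2$ be least with $p^{m_0}\geq49$, so that $d=p^{m_0-1}$. Let $U\leq1+p\ZZ_p$ be the image of the cyclotomic character of $K$, an open subgroup. Choose the least $m\geq m_0$ with $1+p^{m-1}\ZZ_p\leq U$, and put $n=[L_m:K]$. If $m=m_0$, then $n\leq p^{m_0-1}$. If $m>m_0$ and $p$ is odd, then $U=1+p^{m-1}\ZZ_p$ and $n=p$. If $m>m_0$ and $p=2$, then $U\cap(1+4\ZZ_2)=1+2^{m-1}\ZZ_2$ and $n\leq4$. In all cases $n\leq d$.

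Suppose that $\delta_n(A)=0$. For $\kappa\in\Pic(B_m)$ and $\sigma\in\Gal(L_m/K)$, the class $\kappa^\sigma\kappa^{-1}$ lies in $J_m$. By Lemma \ref{l:kernel} it has $p$-power order, so its image in $C_m$ is trivial. Thus $\Gal(L_m/K)$ acts trivially on $C_m$. But its image in $\Gal(F_m/\QQ)$ contains $\Gal(F_m/F_{m-1})$ by the choice of $m$, contradicting Lemma \ref{l:growth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main1}]
In each case one of Propositions \ref{p:case1}, \ref{p:case2} and \ref{p:case3} provides $r\leq d$ with $\delta_r(A)\geq1$. Proposition \ref{p:superadd} then gives $\delta_n(A)\geq\lfloor n/r\rfloor\geq\lfloor n/d\rfloor$.
\end{proof}

\section{Cyclotomic rings in rank two}\label{s:cyclo}

Throughout this section $p=11$ or $p\geq17$, $K=\QQ(\zeta_p)$, $A=\ZZ[\zeta_p,1/p]$ and $\Gamma=\GL_2(A)$.

For these primes the modular curve $X_0(p)$ has positive genus. The Atkin--Lehner involution $w$ has a fixed point, so the quotient by $w$ has smaller genus. Hence there is a normalized newform $f$ of weight two for $\Gamma_0(p)$ with $wf=-f$. Writing $a_i$ for its Fourier coefficients, this means that $a_p=1$. Fix a prime $\fp$ of $\overline\QQ$ above $p$, and let $\omega$ denote the mod-$p$ cyclotomic character.

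\begin{thm}\label{t:modular}
The following hold.
\begin{itemize}
\item[(1)] There is a semisimple representation $\bar\rho:\Gal(\overline\QQ/\QQ)\to\GL_2(\overline\FF_p)$, unramified outside $p$, for which Frobenius at a prime $q\neq p$ has characteristic polynomial $t^2-a_qt+q$ modulo $\fp$. Its restriction to a decomposition group at $p$ has composition factors $1$ and $\omega$.
\item[(2)] $\bar\rho$ is not isomorphic to $1\oplus\omega$.
\end{itemize}
\end{thm}

\begin{proof}
For (1), see \cite[Theorem 3.1]{DDT97}. If $\bar\rho\cong1\oplus\omega$, then the reduction of $f$ is killed by the Eisenstein ideal. By \cite[Proposition II.9.7]{Ma77} the index of this ideal in the Hecke algebra is the numerator of $(p-1)/12$, which is prime to $p$. This proves (2).
\end{proof}

\begin{lem}\label{l:eigen}
Let $q$ be a prime that splits completely in $K$, and suppose that a prime $\fq$ of $A$ above $q$ is principal. Then $a_q$ is an eigenvalue of $T_{\fq,1}$ on $H^*(\Gamma;\CC)$.
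\end{lem}

\begin{proof}
Since $a_p=1$, the automorphic representation of $f$ has the Steinberg representation as its component at $p$. Let $\Pi$ be its base change to the cyclic extension $K$ \cite{L80}. Then $\Pi$ has trivial central character and is Steinberg at the place above $p$, so it is cuspidal. It is unramified at all other finite places, and its Hecke eigenvalue at $\fq$ is $a_q$. Each archimedean component is the base change of the discrete series of weight two, which has non-zero continuous cohomology in degree one. The same is true of the Steinberg representation \cite[Chapters III and X]{BW00}. By the K\"unneth formula, the representation $\Pi_S$ of $G_S=\prod_{v\in S}\PGL_2(K_v)$ has non-zero cohomology.

Let $\overline\Gamma=\Gamma/A^\times$, an $S$-arithmetic lattice in $G_S$. Restrict to $G_S$ those forms in $\Pi$ that are spherical outside $S$. This gives a $G_S$-map from $\Pi_S$ to the cusp forms on $\overline\Gamma\backslash G_S$, and $T_{\fq,1}$ acts on its image as $a_q$. The map is non-zero. Indeed, by strong approximation for the additive group, the restriction of a form to $G_S$ determines that of its Whittaker function. The spherical Whittaker functions outside $S$ are non-zero at the identity, since $K/\QQ$ is unramified there.

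As $\Pi_S$ is irreducible, it is thus a summand of the space of cusp forms. Cuspidal cohomology injects into $H^*(\overline\Gamma;\CC)$ \cite[Sections 5 and 6]{BLS96}, and the map commutes with Hecke operators. So $a_q$ is an eigenvalue on $H^*(\overline\Gamma;\CC)$. Finally, inflation to $H^*(\Gamma;\CC)$ commutes with $T_{\fq,1}$, and it is injective because $\SL_2(A)\to\overline\Gamma$ has finite kernel and image of finite index.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main2}]
By Proposition \ref{p:superadd} it is enough to show that $\delta_2(A)>0$. Suppose that $\delta_2(A)=0$.

Let $H$ be the Hilbert class field of $K$, and let $q$ be a prime that splits completely in $H$. Then $q\equiv1\pmod p$ and Lemma \ref{l:eigen} applies. So for some $i$, the number $a_q$ is an eigenvalue of $T_{\fq,1}$ on the lattice $H^i(\Gamma;\ZZ)/\mathrm{torsion}$. The reduction of this lattice modulo $p$ is a subquotient of $H^i(\Gamma)$, on which $T_{\fq,1}=2$ by Proposition \ref{p:scalar}. Hence $a_q\equiv2$ modulo $\fp$.

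By Chebotarev's theorem, $\bar\rho$ takes every element of $\Gal(\overline\QQ/H)$ to a unipotent matrix. This subgroup is normal and $\bar\rho$ is semisimple, so $\bar\rho$ factors through $\Gal(H/\QQ)$. The prime of $K$ above $p$ is principal and so splits completely in $H$. Therefore $\Gal(H/\QQ)=C\rtimes\langle\sigma\rangle$, where $C=\Gal(H/K)$ is abelian and $\langle\sigma\rangle\cong\Gal(K/\QQ)$ is a decomposition group at $p$.

We claim that $\bar\rho$ has abelian image. This is clear if $C$ acts by scalars. Otherwise $C$, which acts semisimply, has exactly two eigenlines, and $\sigma$ permutes them. By Theorem \ref{t:modular}(1) the trace of $\bar\rho(\sigma)$ is $1+\omega(\sigma)$, which is non-zero as $p>3$. So $\sigma$ preserves both lines, and the claim follows.

An abelian extension of $\QQ$ inside $H$ is unramified at the finite primes other than $p$ and tamely ramified at $p$. By the Kronecker--Weber theorem it lies in $K$. Thus $\bar\rho$ factors through $\Gal(K/\QQ)$, and Theorem \ref{t:modular}(1) gives $\bar\rho\cong1\oplus\omega$. This contradicts Theorem \ref{t:modular}(2).
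\end{proof}

\begin{thebibliography}{HLS95}

\bibitem[A99]{A99}
{\sc M. F. Anton}, On a conjecture of Quillen at the prime $3$. \emph{J. Pure Appl. Algebra \bf144} (1999), 1--20.

\bibitem[A03]{A03}
{\sc M. F. Anton}, An elementary invariant problem and general linear group cohomology restricted to the diagonal subgroup. \emph{Trans. Amer. Math. Soc. \bf355} (2003), 2327--2340.

\bibitem[As92]{As92}
{\sc A. Ash}, Galois representations attached to mod $p$ cohomology of $\GL(n,\ZZ)$. \emph{Duke Math. J. \bf65} (1992), 235--255.

\bibitem[As03]{As03}
{\sc A. Ash}, Smith theory and Hecke operators. \emph{J. Algebra \bf259} (2003), 43--58.

\bibitem[BLS96]{BLS96}
{\sc A. Borel, J.-P. Labesse and J. Schwermer}, On the cuspidal cohomology of $S$-arithmetic subgroups of reductive groups over number fields. \emph{Compositio Math. \bf102} (1996), 1--40.

\bibitem[BS76]{BS76}
{\sc A. Borel and J.-P. Serre}, Cohomologie d'immeubles et de groupes $S$-arithm\'etiques. \emph{Topology \bf15} (1976), 211--232.

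\bibitem[BW00]{BW00}
{\sc A. Borel and N. Wallach}, \emph{Continuous Cohomology, Discrete Subgroups, and Representations of Reductive Groups}. Second edition, Amer. Math. Soc., Providence, 2000.

\bibitem[B78]{B78}
{\sc W. Browder}, Algebraic $K$-theory with coefficients $\ZZ/p$. In \emph{Geometric Applications of Homotopy Theory I}, Lecture Notes in Math. 657, Springer, 1978, 40--84.

\bibitem[DDT97]{DDT97}
{\sc H. Darmon, F. Diamond and R. Taylor}, Fermat's Last Theorem. In \emph{Elliptic Curves, Modular Forms and Fermat's Last Theorem}, second edition, International Press, 1997, 2--140.

\bibitem[D98]{D98}
{\sc W. G. Dwyer}, Exotic cohomology for $\GL_n(\ZZ[1/2])$. \emph{Proc. Amer. Math. Soc. \bf126} (1998), 2159--2167.

\bibitem[GL98]{GL98}
{\sc D. J. Green and I. J. Leary}, The spectrum of the Chern subring. \emph{Comment. Math. Helv. \bf73} (1998), 406--426.

\bibitem[H99]{H99}
{\sc H.-W. Henn}, The cohomology of $\SL(3,\ZZ[1/2])$. \emph{$K$-Theory \bf16} (1999), 299--359.

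\bibitem[HLS95]{HLS95}
{\sc H.-W. Henn, J. Lannes and L. Schwartz}, Localizations of unstable $A$-modules and equivariant mod $p$ cohomology. \emph{Math. Ann. \bf301} (1995), 23--68.

\bibitem[K80]{K80}
{\sc W. van der Kallen}, Homology stability for linear groups. \emph{Invent. Math. \bf60} (1980), 269--295.

\bibitem[L80]{L80}
{\sc R. P. Langlands}, \emph{Base Change for $\GL(2)$}. Annals of Mathematics Studies 96, Princeton University Press, 1980.

\bibitem[LS24]{LS24}
{\sc I. J. Leary and J. Semeraro}, Spectra of subrings of cohomology generated by characteristic classes for fusion systems. arXiv preprint (2024).

\bibitem[Ma77]{Ma77}
{\sc B. Mazur}, Modular curves and the Eisenstein ideal. \emph{Publ. Math. IH\'ES \bf47} (1977), 33--186.

\bibitem[Mi71]{Mi71}
{\sc J. Milnor}, \emph{Introduction to Algebraic $K$-Theory}. Annals of Mathematics Studies 72, Princeton University Press, 1971.

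\bibitem[M92]{M92}
{\sc S. A. Mitchell}, On the plus construction for $B\GL\,\ZZ[\frac12]$ at the prime $2$. \emph{Math. Z. \bf209} (1992), 205--222.

\bibitem[Q71]{Q71}
{\sc D. Quillen}, The spectrum of an equivariant cohomology ring. I, II. \emph{Ann. of Math. \bf94} (1971), 549--572 and 573--602.

\bibitem[RW15]{RW15}
{\sc A. D. Rahm and M. Wendt}, A refinement of a conjecture of Quillen. \emph{C. R. Math. Acad. Sci. Paris \bf353} (2015), 779--784.

\bibitem[TV16]{TV16}
{\sc D. Treumann and A. Venkatesh}, Functoriality, Smith theory, and the Brauer homomorphism. \emph{Ann. of Math. \bf183} (2016), 177--228.

\bibitem[W97]{W97}
{\sc L. C. Washington}, \emph{Introduction to Cyclotomic Fields}. Second edition, Graduate Texts in Mathematics 83, Springer, 1997.

\bibitem[We13]{We13}
{\sc C. A. Weibel}, \emph{The $K$-book}. Graduate Studies in Mathematics 145, Amer. Math. Soc., Providence, 2013.

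\end{thebibliography}
\end{document}
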